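\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\newtheorem{assump}[lem]{Assumption}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rest}{Result}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cc}{\mathbf{C}}
\newcommand{\bb}{\mathbf{B}}
\newcommand{\ms}{\mathbf{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

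\title[Stable singularities can be arbitrarily complicated]{Stable singularities of area-minimizing submanifolds can be arbitrarily complicated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau and White asked which singularities of area-minimizing submanifolds survive perturbations of the metric. We prove that the surviving singularities are as varied as projective manifolds. Let $C$ be the affine cone over a high Veronese embedding of any projective manifold whose dimension exceeds an absolute constant. For all large $k$, there is an open set of metrics in which every minimizer of a prescribed homology class has $C\times\R^k$ as a tangent cone. Likewise, every closed connected embedded minimal submanifold of a round sphere is a factor of the link of a stable singularity. In particular, on an open set of metrics on a torus, every minimizer of a fixed class has uncountably many non-congruent tangent cones. The results hold in both integral and mod $2$ homology, and no cobordism obstruction is involved.
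\end{abstract}

\maketitle

\section{Introduction}

By the work of Federer and Fleming \cite{FF,Fl}, each integral or mod $2$ homology class of a closed Riemannian manifold contains a current of least area. We call it an area-minimizing submanifold, or a minimizer, and we write $d$ for its dimension and $c$ for its codimension. A minimizer is smooth away from a set of dimension at most $d-2$ \cite{Fe70,Alm}. Its singularities can be very complicated, since complex subvarieties of K\"ahler manifolds minimize area \cite[5.4.19]{Fe}. K\"ahler metrics are special, however, and one may hope that most of this complexity disappears in a typical metric. This leads to the following question of Yau \cite[Problem 108]{Y1}, \cite{Y2} and White \cite[Problem 5.16]{Pr}.

\begin{ques}\label{q}
What is the structure of the singular set of a minimizer, and which singularities survive all small perturbations of the ambient metric?
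\end{ques}

No singularity survives for surfaces \cite{Wh}, or for integral hypersurfaces of dimension at most $10$ \cite{HS,Sm,CMS,CMSW}. Liu proved that some do survive in integral homology when $d\ge5$, $c\ge3$ or $3\le c\le d\le4$ \cite{L1}, and in mod $2$ homology whenever $d\ge3$, $c\ge2$ \cite{L2}. His examples rest on two topological mechanisms. Either two sheets cross transversely, or the link of the singularity is a projective plane, which bounds no manifold.

The next problem is to determine which singularities are stable, and the evidence so far points to a short list. Carlotto, Li and Wang \cite{CLW1} consider minimal submanifolds all of whose singular points have multiplicity one tangent cones with smooth links. They prove that in a generic metric each link has the least possible Morse index, namely $d+c$. In $S^4$ the only minimal surface with this index is the Veronese projective plane \cite{CLW3}. They also have a persistence theory \cite{CLW2} for links whose index and nullity come entirely from Euclidean motions.

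We show that in high dimension and codimension the truth is the opposite.

\begin{rest}
Every projective manifold, and every minimal submanifold of a round sphere, occurs in a stable singularity of area-minimizing submanifolds. Even for fixed $d$ and $c$ there can be uncountably many stable singularities.
\end{rest}

To be precise we fix the same setting as in \cite{L2}.

\begin{assump}\label{as}
$M^{d+c}$ is a closed connected smooth manifold, $d,c\ge2$, and $\mathcal{G}$ is $\Z$ or $\Z/2\Z$. The class $[\Si]\in H_d(M,\mathcal{G})$ is non-zero and is represented by a smoothly embedded submanifold.
\end{assump}

A \emph{regular cone} $C^m\subset\R^{m+c}$ is the cone over a closed, connected, embedded minimal submanifold $\La^{m-1}$ of the unit sphere that is not totally geodesic. We call $\La$ the link. For a minimizer $T$, let $\sing_CT$ be the set of points at which $T$ has a unique tangent cone, of multiplicity one and congruent to $C\times\R^{d-m}$.

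\begin{defn}\label{defst}
A regular cone $C^m\subset\R^{m+c}$ is \emph{eventually stable} over $\mathcal{G}$ if there is $d_0\ge m$ with the following property. For every $d\ge d_0$ and every $(M^{d+c},[\Si])$ as in Assumption \ref{as}, there is a non-empty open set $\Omega$ of smooth metrics on $M$ such that
\[
\mathcal{H}^{d-d_0}(\sing_CT)>0
\]
for every $g\in\Omega$ and every $g$-minimizer $T$ in $[\Si]$.
\end{defn}

Thus we ask that the exact tangent cone persist, and not only that some singularity remain. Our main theorems are the following.

\begin{thm}\label{thmc}
There is an absolute constant $q_0$ with the following property. Let $X\subset\CP^N$ be a smooth connected projective variety of dimension at least $q_0$. Then for all large $\ell$, the affine cone over the $\ell$-th Veronese embedding of $X$ is eventually stable over $\Z$ and over $\Z/2\Z$.
\end{thm}

We have not optimized $q_0$, and the proof gives $q_0=8000$. Every projective manifold is covered after multiplication by a projective space.

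\begin{thm}\label{thmr}
Let $Y$ be any closed, connected, embedded minimal submanifold of positive dimension in a round sphere. For suitable $a$ and all large $b$, there is a regular cone with link diffeomorphic to $Y\times\CP^a\times S^b$ that is eventually stable over $\Z/2\Z$. If $Y$ is orientable, it is eventually stable over $\Z$ as well.
\end{thm}

The cone over $Y$ itself need not be minimizing, or even stable. For instance, $Y$ can be a Lawson surface \cite{Ls} of any genus. All the links in Theorems \ref{thmc} and \ref{thmr} are connected and bound smooth manifolds, so neither of the known mechanisms explains their persistence.

\begin{thm}\label{thmu}
For some $d,c$ there are a class $[\Si]\in H_d(\TT^{d+c},\mathcal{G})$ and a non-empty open set of metrics on the torus $\TT^{d+c}$ in which every minimizer in $[\Si]$ has uncountably many pairwise non-congruent tangent cones.
\end{thm}

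So no countable list of cones describes the singularities of generic minimizers.

All three theorems follow from one criterion. For $p\in\La$ let $N_p$ be the normal space of $C$ at $p$, and let $v^\perp$ or $v^{N_p}$ denote the projection of a vector $v$ to it. Let $A^\nu$ be the shape operator of $\La$ in the direction $\nu\in N_p$, and $|A^\nu|$ its Hilbert--Schmidt norm. Set
\[
\alpha=\max_{|\nu|=1}|A^\nu|,\qquad
\kappa=\sup_{p\ne p'\in\La}\frac{2|(p')^{N_p}|}{|p-p'|^2},\qquad
K=\max\{1,\alpha,\kappa\}.
\]
For normal fields $\psi$ on $\La$ set
\[
Q(\psi)=\int_\La|\nabla^\perp\psi|^2-|A^\psi|^2 .
\]
The second variation of the area of $\La$ in the sphere is $Q(\psi)-(m-1)\int|\psi|^2$.

\begin{thm}\label{thmm}
Let $C^m\subset\R^{m+c}$, $c\ge2$, be a regular cone such that
\begin{enumerate}
\item[(A1)] $m\ge1000K^2$;
\item[(A2)] $Q(\psi)\ge0$, with equality only for the translation fields $\psi=v^\perp$, $v\in\R^{m+c}$.
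\end{enumerate}
Then $C$ is eventually stable over $\Z/2\Z$, and over $\Z$ if $\La$ is orientable. One can take $d_0=m+e$, where $e$ is the index plus the nullity of $\La$, not counting the fields induced by translations and rotations.
\end{thm}

The index of the link can be arbitrarily large, and its Jacobi fields need not be integrable. Both hypotheses are preserved when $C$ is placed in a larger Euclidean space. Hence Theorems \ref{thmc} and \ref{thmr} hold in every sufficiently large codimension, with $d_0$ depending on the codimension.

\subsection{Plan of our proof}
The cone $C$ has $e$ Jacobi fields $r^{\ga_i}\psi_i$ of degree $\ga_i\le1$ that do not come from Euclidean motions. A minimal submanifold near $C\times\R^k$ contains each of them with a coefficient $b_i(y)$ that varies along $\R^k$. To have the tangent cone $C\times\R^k$ at $y$, the function $b_i$ should vanish at $y$ to order greater than $1-\ga_i$. If $\ga_i<0$, this imposes more than $k$ conditions on $k$ variables, and we do not expect it to happen robustly. Hypothesis (A2) says that all $\ga_i>0$. Then any zero of the map $b:\R^k\to\R^e$ is enough, and for $k\ge e$ a zero can be forced by degree theory.

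We turn this picture into a proof in four steps.
\begin{enumerate}
\item Where $b\ne0$ the singularity changes in an unknown way. We control this region by a function that vanishes exactly on the cone and is subharmonic on all minimal submanifolds of the same dimension. This uses (A1).
\item We show that if $b$ is small at one scale, then the submanifold is closer to the cylinder at the next scale, and the normalized value of $b$ is expanded. A degree argument then finds centers at which $b$ stays small at all scales.
\item We construct an open set of metrics whose minimizers start this iteration with degree one.
\item We verify (A1) and (A2) for Veronese embeddings and for tensor products with large spheres.
\end{enumerate}

Several ideas are borrowed. The blow-up analysis at cylindrical cones goes back to Simon \cite{Si2}. Weighted sup norms and barriers were used to exclude concentration along the spine by Sz\'ekelyhidi \cite{Sz1} and Edelen--Sz\'ekelyhidi \cite{ES}, for hypersurfaces. Sz\'ekelyhidi \cite{Sz2} built isolated singularities with cylindrical tangent cones from coefficients vanishing to high order. Eliminating finitely many growing modes by a degree argument is Wa\.zewski's method, as used by Vel\'azquez \cite{Ve}. Here the shooting parameter is the position of a point on one fixed minimizer. That high dimension compensates for bounded curvature is familiar from Lawlor's criterion \cite{Lw} and its application to minimal products \cite{TZ}. The cohomology vanishing in Step (4) is the one behind Schlessinger's work on deformations of cones \cite{Sc}.

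\subsection{Overview of the paper}
Section \ref{secb} fixes notation and recalls standard facts. Section \ref{secf} constructs the barrier. Sections \ref{secj} and \ref{secs} carry out Step (2), first for Jacobi fields and then for stationary varifolds. Section \ref{secm} proves Theorem \ref{thmm}. Section \ref{sece} proves Theorems \ref{thmc}, \ref{thmr} and \ref{thmu}. Section \ref{secd} discusses what remains open.

\section{Basic definitions}\label{secb}

\subsection{The cone and the cylinder}
Through Section \ref{secm}, the cone $C\subset\R^n$, $n=m+c$, satisfies (A1) and (A2). We fix $k\ge e$ and write
\[
d=m+k,\qquad \cc=C\times\R^k\subset\R^n\times\R^k,\qquad \bb_s=\{(z,y):|z|<s,\ |y|<s\}.
\]
Regular points of $\cc$ are written $(rp,y)$ with $r>0$ and $p\in\La$. Constants in $O(\cdot)$ depend only on $\cc$ unless we say otherwise.

Let $\mathcal L$ be the self-adjoint operator of $Q$, and let $\{\psi_j\}$ be an $L^2$-orthonormal basis of eigenfields, with eigenvalues $\mu_j\ge0$. Define $\ga_j\ge0$ by $\ga_j(\ga_j+m-2)=\mu_j$. A normal field $u$ on the regular part of $\cc$ is a Jacobi field if
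\begin{equation}\label{jac}
u_{rr}+\frac{m-1}{r}u_r+\Delta_yu=\frac{\mathcal Lu}{r^2}.
\end{equation}
Its coefficients are $u_j(r,y)=\int_\La\langle u(rp,y),\psi_j(p)\rangle$.

By (A2), the eigenspace with $\ga=0$ consists of the translation fields. The rotation fields $(Bp)^\perp$, $B\in\mathfrak{so}(n)$, have $\ga=1$. We choose the basis so that the indices with $\ga_j\le1$ split into three sets. Those in $J_T$ span the translation fields, those in $J_R$ span the rotation fields, and the remaining ones are $1,\dots,e$. This is the number $e$ of Theorem \ref{thmm}. Since $\ga_1,\dots,\ga_e>0$, we can fix $\e\in(0,\frac14)$ such that
\begin{equation}\label{eps}
\ga_1,\dots,\ga_e\ge2\e,\qquad\text{and no }\ga_j\text{ lies in }(1,1+2\e].
\end{equation}

\subsection{Facts about stationary varifolds}
A minimizer, integral or mod $2$, defines a stationary integral varifold. We use the compactness and constancy theorems for currents and varifolds freely \cite{Fe,Fl,Si1}, together with the following.

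\begin{fact}[\cite{A1,A2,Si1}]\label{fall}
Let $V_i$ be integral varifolds with locally bounded mass, stationary for metrics that converge in $C^3$.
\begin{enumerate}
\item A subsequence converges to a stationary integral varifold, and the supports converge locally in Hausdorff distance.
\item Near points where the limit is smooth with multiplicity one, the $V_i$ converge as $C^2$ graphs. The same holds at a boundary point if the $V_i$ are minimizers with smoothly converging embedded boundaries and the varifold limit is a smooth multiplicity one manifold with boundary.
\item If the $V_i$ come from minimizers that converge as currents, then the limit varifold is that of the limit current, away from the boundaries.
\end{enumerate}
\end{fact}

We write $\tr_P$ for the trace of a quadratic form over a plane $P$.

\begin{fact}\label{fmax}
Let $V$ be a $d$-varifold that is stationary near the closure of a bounded open set $O$. Let $\phi$ be a $C^2$ function with $\tr_P\nabla^2\phi>0$ for all tangent $d$-planes $P$ in $O$. If $\supp V\cap\overline O\ne\emptyset$, then the maximum of $\phi$ on this set is attained on $\pd O$.
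\end{fact}
\begin{proof}
Otherwise choose $s$ below the maximum and above all values of $\phi$ on $\supp V\cap\pd O$. The field $(\phi-s)_+^2\nabla\phi$ on $O$ vanishes near $\supp V\cap\pd O$, and its first variation is positive.
\end{proof}

\section{A barrier for the cone}\label{secf}

\begin{lem}\label{lbar}
There is a function $f\ge0$ of class $C^2$ on $\R^n$, homogeneous of degree $4$, such that
\begin{enumerate}
\item $f^{-1}(0)=C$, and $f=|z|^2\dist(z,C)^2$ in a conical neighborhood of $C\setminus\{0\}$;
\item regarded as a function on $\R^n\times\R^k$, it satisfies $\tr_P\nabla^2f\ge0$ for every $d$-plane $P$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $t_0=1/(10K)$. Choose a smooth concave function $h$ on $[0,\infty)$ with $h(\sigma)=\sigma$ for $\sigma\le t_0^2$, with $h$ constant for $\sigma\ge3t_0^2$, and with $|h''|\le t_0^{-2}$. Then $0\le h'\le1$ and $\sigma h'\le h$, and $h\ge\sigma/4$ on $[0,4t_0^2]$. Define
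\[
f(z)=|z|^4\,h\big(\dist(z,C)^2/|z|^2\big).
\]
Property (1) is clear. Where $\dist(z,C)^2>3t_0^2|z|^2$, the function is a positive multiple of $|z|^4$ and is convex. So let $|z|=1$, $s=\dist(z,C)<2t_0$ and $\sigma=s^2$.

Write $z=rp+\xi$ with $p\in\La$, $\xi\in N_p$, $|\xi|=s$ and $r^2=1-\sigma\ge\frac{24}{25}$. For $p'\in\La$ we have
\[
\langle z,p'\rangle\le r-\tfrac12(r-\kappa s)|p-p'|^2 .
\]
Since $\kappa s\le\frac15$, the nearest point $rp$ is unique and non-degenerate. Thus $D=\frac12\dist(\cdot,C)^2$ is smooth near $z$. It follows that $f$ is smooth away from $0$, and by homogeneity it is $C^2$ on $\R^n$.

Let $\Pi_T,\Pi_N$ be the projections to $T_pC$ and $N_p$. Let $H=A^\xi/r$, extended by zero on $\R p\oplus N_p$. Then
\[
\nabla D=\xi,\qquad\nabla^2D=\Pi_N-E,\qquad E=H(I-H)^{-1}.
\]
We have $\tr H=0$ and $|H|\le Ks/r\le\frac14$. Hence $\|E\|\le\frac12$ and
\[
\tr E=\tr\big(H^2(I-H)^{-1}\big)\le2K^2\sigma .
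\]

Let $P$ be an $m$-plane in $\R^n$, identified with its orthogonal projection. Since $\dim P=\dim T_pC$, we can set
\[
\vartheta^2=\tr(P\Pi_N)=\tr\big((I-P)\Pi_T\big).
\]
Then $|P\xi|\le\vartheta s$, and
\begin{equation}\label{hd}
\tr_P\nabla^2D=\vartheta^2-\tr E+\tr\big((I-P)E\big)\ge\tfrac12\vartheta^2-2K^2\sigma .
\end{equation}
The chain rule gives, with $h$ and its derivatives evaluated at $\sigma$,
\begin{align*}
\tr_P\nabla^2f={}&2m(2h-\sigma h')+2h'\tr_P\nabla^2D+8(h-\sigma h')|Pz|^2\\
&+8h'\langle Pz,P\xi\rangle+4h''|P(\xi-\sigma z)|^2 .
\end{align*}
The first term is at least $m\sigma/2$, and the third is non-negative. The fourth is at least $-8h'\vartheta s\ge-h'(\vartheta^2+16\sigma)$. Since $|\xi-\sigma z|^2\le\sigma$, the last is at least $-400K^2\sigma$. With \eqref{hd} and (A1) we obtain
\[
\tr_P\nabla^2f\ge(m/2-420K^2)\sigma\ge0 .
\]

So the sum of the $m$ smallest eigenvalues of $\nabla^2f$ is non-negative everywhere, and hence all its other eigenvalues are non-negative. Passing to $\R^n\times\R^k$ adds $k$ zero eigenvalues. Any $d$ of the resulting eigenvalues include at least $m$ of the old ones, so their sum is non-negative. This proves (2).
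\end{proof}

Since $f\ge0$ is $C^2$, the function $\sqrt f$ is Lipschitz on bounded sets.

\section{Jacobi fields on the cylinder}\label{secj}

\subsection{Expansion along the spine}
Expansions of this kind are due to Simon \cite{Si2}. Under (A2) the proof is short.

\begin{lem}\label{lexp}
Let $u$ be a Jacobi field on the regular part of $\cc\cap\bb_1$ with $r|u|\le1$. For each $j$ with $\ga_j\le1$ there is a function $b_j(y)$, of $C^2$ norm $O(1)$, such that on $\bb_{1/4}$
\[
u_j=b_j(y)r^{\ga_j}+O(r^2),\qquad\nabla_yu_j=\nabla b_j(y)r^{\ga_j}+O(r^2).
\]
Moreover $w=u-\sum_{\ga_j\le1}u_j\psi_j$ is $O(r^{1+2\e})$ on $\bb_{1/4}$.
\end{lem}
\begin{proof}
Regard functions of $(r,y)$ as functions on $\R^m\times\R^k$ that are radial in the first factor. By \eqref{jac}, $\Delta u_j=\mu_ju_j/r^2$ away from the axis $\{r=0\}$.

Consider any solution $v$ of this equation for which $rv$ is locally bounded. By interior estimates at scale $r$, the function $r^2|\nabla v|$ is locally bounded too. Since $m\ge5$, we have $v\in H^1_{\rm loc}$, and cutting off near the axis produces errors that tend to zero. Since $\mu_j\ge0$, it follows that $v$ satisfies the Caccioppoli inequality and that $|v|$ is subharmonic across the axis. Thus $\sup|v|$ and $\|\nabla v\|_{L^2}$ on a smaller domain are bounded in terms of $\|v\|_{L^2}$.

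Apply this to $u_j$, then to its difference quotients in $y$, and repeat. We find that $u_j$ and its $y$-derivatives up to order four are $O(1)$ on $\bb_{1/2}$. For $\ga=\ga_j\le1$ the equation reads
\[
\pd_r\big(r^{m-1+2\ga}\pd_r(r^{-\ga}u_j)\big)=-r^{m-1+\ga}\Delta_yu_j=O(r^{m-1+\ga}).
\]
Integrate from $r=0$. The constant of integration vanishes because $u_j$ is bounded. So $\pd_r(r^{-\ga}u_j)=O(r^{1-\ga})$, and $r^{-\ga}u_j=b_j(y)+O(r^{2-\ga})$. The same argument applies to the first and second $y$-derivatives of $u_j$. This proves the first assertion.

Next let $U(r,y)$ be the $L^2(\La)$ norm of $w$, and put $\ga=1+2\e$. By \eqref{eps} there is $\mu>\ga(\ga+m-2)$ such that $\Delta U\ge\mu U/r^2$ wherever $U>0$ and $r>0$. Also $U=O(1/r)$. As above, $U$ is subharmonic across the axis, so it is $O(1)$ on $\bb_{3/4}$. For $|y_0|<\frac12$ and $\eta>0$ consider
\[
\overline U=c_1\big(|y-y_0|^2+c_2r^\ga\big)+\eta/r\qquad\text{on }\{0<r<\tfrac12,\ |y-y_0|<\tfrac14\}.
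\]
Since $\ga<2$, we have $\Delta\overline U\le\mu\overline U/r^2$ when $c_2$ is large. When $c_1$ is large, $\overline U\ge U$ on the outer boundary and near the axis. The maximum principle gives $U\le\overline U$. Letting $\eta\to0$ yields $U(r,y_0)=O(r^\ga)$. Interior estimates at scale $r$ turn this into the pointwise bound for $w$.
\end{proof}

\subsection{Passing to the next scale}\label{secmeas}
We need to read off the low modes from the regular part of the cylinder. Let $\rho\in(0,\frac18)$, and let $u$ be a $C^1$ normal field defined near $\{r=\rho,\ y=0\}$. Define
\[
\beta(u)=\big(\rho^{-\ga_i}u_i(\rho,0)\big)_{1\le i\le e}\in\R^e .
\]
Choose $v\in\R^n$, $B\in\mathfrak{so}(n)$ and a linear map $L:\R^k\to\R^n$, depending linearly on the right-hand sides below, such that
\begin{gather*}
v^\perp=\sum_{j\in J_T}u_j(\rho,0)\psi_j,\qquad
(Bp)^\perp=\sum_{j\in J_R}\rho^{-1}u_j(\rho,0)\psi_j,\\
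(Ly)^\perp=\sum_{j\in J_T}\big(y\cdot\nabla_yu_j(\rho,0)\big)\psi_j .
\end{gather*}
The map $S(z,y)=(Bz+Ly,-L^Tz)$ is skew-symmetric, so $Z(x)=(v,0)+Sx$ is a Killing field. Finally, for $\theta\in(0,1)$ put
\[
\mathsf A=\operatorname{diag}\big(\theta^{\ga_1-1-\e},\dots,\theta^{\ga_e-1-\e}\big).
\]

\begin{lem}\label{llin}
For every sufficiently small $\theta$ there is $\tau_0>0$ such that for every $\tau\in(0,\tau_0]$ we can choose $\rho$ with the following property. If $u$ is as in Lemma \ref{lexp} and $|\beta(u)|\le\tau$, then
\[
\tilde u(x)=\theta^{-1-\e}(u-Z^\perp)(\theta x)
\]
satisfies $|\tilde u|\le\frac14$ on $\bb_3$, and $|\beta(\tilde u)-\mathsf A\beta(u)|\le\tau/2$.
\end{lem}
\begin{proof}
By Lemma \ref{lexp}, $\beta_i(u)=b_i(0)+O(\rho)$. We estimate the coefficients of $u-Z^\perp$ on $\bb_{3\theta}$. For $j\in J_T$ the coefficient is
\[
u_j(r,y)-u_j(\rho,0)-y\cdot\nabla_yu_j(\rho,0)=O(\theta^2+\rho^2).
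\]
For $j\in J_R$ it is
\[
r\big(b_j(y)-b_j(0)+O(\rho)\big)+O(r^2)=O(\theta^2+\rho).
\]
For $1\le i\le e$ it is
\[
r^{\ga_i}\big(\beta_i(u)+O(\rho)+O(\theta)\big)+O(r^2)=O(\tau+\rho+\theta^{1+2\e}).
\]
The last estimate is where we use $\ga_i\ge2\e$. Adding the bound for $w$, we get
\[
|\tilde u|=O\big(\theta^\e+\theta^{-2}(\tau+\rho)\big)\quad\text{on }\bb_3 .
\]
The field $Z^\perp$ has no component along $\psi_1,\dots,\psi_e$. Therefore
\[
\beta_i(\tilde u)=\theta^{-1-\e}\rho^{-\ga_i}u_i(\theta\rho,0)=\theta^{\ga_i-1-\e}\big(\beta_i(u)+O(\rho)\big).
\]
Now choose $\theta$, then $\tau_0$, then $\rho$.
\end{proof}

We fix $\theta<\frac1{16}$ as in Lemma \ref{llin}. We take it so small that $\theta^{-\e}\ge3$ and that $\theta^{1-3\e}$ is less than a dimensional constant which appears in the proof of Lemma \ref{lstep}. In particular $|\mathsf A\xi|\ge3|\xi|$ for all $\xi\in\R^e$. The number $\tau\le\tau_0$ will be specified in \eqref{tau} in terms of $\cc$ alone, and it determines $\rho$.

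\section{Finding the singular points}\label{secs}

Nothing in this section requires the varifolds to be minimizing.

\subsection{One step of the iteration}

\begin{defn}\label{dclose}
Let $G$ be a smooth metric on $\bb_1$, and let $V$ be a $G$-stationary integral $d$-varifold in $\bb_1$. The pair $(V,G)$ is \emph{$\de$-close} if
\begin{enumerate}
\item $\|G-I\|_{C^3(\bb_1)}\le\de^3$;
\item $f\le\de^2$ on $\supp V$;
\item $\|V\|(\bb_1)\le\frac32\|\cc\|(\bb_1)$, and $\supp V$ meets $\bb_{1/2}$.
\end{enumerate}
\end{defn}

\begin{fact}\label{fblow}
Let $(V_i,G_i)$ be $\de_i$-close with $\de_i\to0$. Then $V_i\to\cc$ in $\bb_1$ with multiplicity one. On compact subsets of $\bb_1\setminus\{z=0\}$, for large $i$, $V_i$ is the graph of a normal field $u^i$ on $\cc$. A subsequence of $u^i/\de_i$ converges in $C^2_{\rm loc}$ to a Jacobi field $u$ with $r|u|\le1$.
\end{fact}
\begin{proof}
Any limit varifold is non-zero and is supported in $\{f=0\}=\cc$. The regular part of $\cc$ is connected, so the limit is an integer multiple of $\cc$. By (3) the multiple is $1$. Fact \ref{fall} gives the graphs. On them $f=(r^2+|u^i|^2)|u^i|^2$, so $r|u^i|\le\de_i$. The metric contributes $O(\de_i^3)$ to the minimal surface system, and Schauder estimates finish the proof.
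\end{proof}

Consequently, if $\de$ is small, every $\de$-close $V$ is the graph of a field $u$ near $\{r=\rho,\ y=0\}$. Section \ref{secmeas} then gives $\beta(u)$, $v$ and $S$, with
\begin{equation}\label{size}
|v|+|S|\le c_3\de
\end{equation}
for a constant $c_3$ depending on $\cc$ and $\rho$.

\begin{lem}\label{lstep}
The following holds for all sufficiently small $\de$. Let $(V,G)$ be $\de$-close, with $|\beta(u)|\le\tau\de$. Let $v'\in\R^k$ be any vector with $|v'|\le|v|$. Define
\begin{gather*}
\Psi(x)=(v,v')+\theta\,G(v,v')^{-1/2}\exp(S)x,\\
V'=\Psi^{-1}(V),\qquad G'=\theta^{-2}\Psi^*G,\qquad\de'=\theta^\e\de .
\end{gather*}
Here $G(v,v')$ is the matrix of $G$ at the point $(v,v')$. Then the restriction of $(V',G')$ to $\bb_1$ is $\de'$-close, and its graph function $u'$ satisfies
\[
\Big|\frac{\beta(u')}{\de'}-\mathsf A\frac{\beta(u)}{\de}\Big|\le\tau .
\]
\end{lem}
\begin{proof}
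We have $G'(0)=I$, and each derivative of $G'$ gains a factor $\theta$. So $\|G'-I\|_{C^3(\bb_3)}$ is at most a dimensional constant times $\theta\de^3$. This is at most $(\de')^3$ by the choice of $\theta$.

It remains to show that the other conclusions hold for large $i$, along a subsequence of any sequence of such data with $\de_i\to0$. By Fact \ref{fblow} we may assume $u^i/\de_i\to u$, with $|\beta(u)|\le\tau$. Let $Z$ and $\tilde u$ be associated with $u$ as in Lemma \ref{llin}. On $\bb_3$ we have
\[
\Psi_i(x)=\theta x+\de_iZ(\theta x)+(0,v_i')+o(\de_i),
\]
and $\cc$ is invariant under translation by $(0,v_i')$. Hence $V_i'\to\cc$ in $\bb_3$, which gives condition (3). Moreover $(u^i)'/\de_i'\to\tilde u$ locally uniformly on the regular part of $\cc\cap\bb_3$. The estimate for $\beta$ now follows from Lemma \ref{llin}. That lemma also shows that, for each fixed $s>0$ and large $i$,
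\begin{equation}\label{outer}
f\le\tfrac14(\de_i')^2\quad\text{on }\supp V_i'\cap\{s\le|z|\le1,\ |y|\le2\}.
\end{equation}

We must extend this bound to the spine. Recall that $\sqrt f$ is Lipschitz and homogeneous, that $\sqrt f\le\de_i$ on $\supp V_i$, and that $|\Psi_i(x)-\theta x|$ is at most a constant times $\de_i$. So there is $\Gamma>0$, independent of $i$ and $s$, with
\[
f\le\Gamma(\de_i')^2\quad\text{on }\supp V_i'\cap\bb_3 .
\]
Fix $s\in(0,1)$ with $\Gamma(k+1)s^2\le\frac12$. For $|y_0|<1$ consider
\[
\phi=f+\Gamma(\de_i')^2\big((k+1)|z|^2-|y-y_0|^2\big)\quad\text{on }O=\{|z|<s,\ |y-y_0|<1\}.
\]
Over any $d$-plane, the Euclidean Hessian of the expression in parentheses has trace at least $2(k+1)m-2k\ge2$. By Lemma \ref{lbar}, in the metric $G_i'$ we get
\[
\tr_P\nabla^2\phi\ge2\Gamma(\de_i')^2-O\big((\de_i')^3\big)>0
\]
for large $i$. On $\supp V_i'\cap\pd O$ we have $\phi\le\frac34(\de_i')^2$. Indeed, this follows from \eqref{outer} where $|z|=s$, and from the definition of $\Gamma$ where $|y-y_0|=1$. By Fact \ref{fmax}, the same bound holds on $\supp V_i'\cap O$. On the slice $y=y_0$ we have $f\le\phi$. Together with \eqref{outer}, this proves condition (2).
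\end{proof}

\subsection{The degree argument}
Write $y=(y',y'')\in\R^e\times\R^{k-e}$, and let $\mathcal D=\{|y'|\le1,\ |y''|\le1\}$.

\begin{prop}\label{pshoot}
There is $\de_*>0$ with the following property. Let $\de\le\de_*$, and let $V$ be an integral varifold that is stationary for a smooth metric $g$ on $\{|z|<1,\ |y|<3\}$. Assume that
\begin{enumerate}
\item[(a)] for each $y\in\mathcal D$, the translate of $(V,g)$ by $(0,-y)$ is $\de$-close;
\item[(b)] its graph function $u^y$ satisfies $\beta(u^y)\cdot y'>\tau\de$ whenever $|y'|=1$.
\end{enumerate}
Then for every $y''$ with $|y''|\le1$ there is a point $(z,y',y'')$ at which $V$ has a unique tangent cone, of multiplicity one and congruent to $\cc$.
\end{prop}
\begin{proof}
Fix $y''$ and put $\de_j=\theta^{j\e}\de$. For $|y'|\le1$ we define affine maps
\[
\Phi_j(x)=x_j+\theta^jR_jx,\qquad x_0=(0,y),\quad R_0=I,
\]
for as long as we can. Suppose that $(V_j,G_j)=(\Phi_j^{-1}(V),\theta^{-2j}\Phi_j^*g)$ is $\de_j$-close. Let $\beta_j(y')$ be the value of $\beta$ on its graph function, divided by $\de_j$. If $|\beta_j(y')|\le\tau$, set $\Phi_{j+1}=\Phi_j\circ\Psi$, with $\Psi$ from Lemma \ref{lstep}.

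We specify $v'$ by requiring that $R_j(v,v')$ have zero $y$-component. By \eqref{size},
\begin{equation}\label{cauchy}
|R_{j+1}-R_j|+\theta^{-j}|x_{j+1}-x_j|\le c_4\de_j .
\end{equation}
So, inductively, $\|R_j-I\|\le\frac1{10}$ if $\de_*$ is small. Then $v'$ is uniquely determined and $|v'|\le|v|$. All the points $x_j$ have the same $y$-component. The varifold $V$ is fixed and is smooth where the measurements are made, so $\Phi_j$ and $\beta_j$ depend continuously on $y'$. By Lemma \ref{lstep}, the pair $(V_{j+1},G_{j+1})$ is $\de_{j+1}$-close, and
\begin{equation}\label{expand}
|\beta_{j+1}-\mathsf A\beta_j|\le\tau .
\end{equation}

We claim that the process never stops for some $y'$. This is clear if $e=0$. For $e\ge1$ we construct open sets $U_0\supset U_1\supset\cdots$ in $\R^e$ such that $\beta_j$ is defined on $\overline{U_j}$ and
\[
|\beta_j|>\tau\ \text{ on }\pd U_j,\qquad\deg(\beta_j,U_j,0)=1 .
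\]
By (b), the unit ball serves as $U_0$. Given $U_j$, let
\[
U_{j+1}=\{y'\in U_j:|\beta_j(y')|<\tau\}.
\]
Then $\overline{U_{j+1}}\subset U_j$, the map $\beta_{j+1}$ is defined on $\overline{U_{j+1}}$, and $|\beta_j|=\tau$ on $\pd U_{j+1}$. On this boundary $|\mathsf A\beta_j|\ge3\tau$. By \eqref{expand}, the segment from $\mathsf A\beta_j$ to $\beta_{j+1}$ stays at distance at least $2\tau$ from the origin there. Since $\det\mathsf A>0$, homotopy invariance and excision give
\[
\deg(\beta_{j+1},U_{j+1},0)=\deg(\beta_j,U_{j+1},0)=\deg(\beta_j,U_j,0)=1 .
\]
This completes the induction. The compact sets $\overline{U_j}$ are non-empty and nested, and any common point $y'$ proves the claim.

For this $y'$, \eqref{cauchy} gives $x_j\to x_\infty$ and $R_j\to R_\infty$, with $|x_j-x_\infty|=o(\theta^j)$. Since $G_j\to I$, the map $R_\infty$ is an isometry onto the tangent space at $x_\infty$ with the metric $g$. By Fact \ref{fblow}, $V_j\to\cc$ in $\bb_1$. Consecutive scales $\theta^j$ have a fixed ratio, so every tangent cone of $V$ at $x_\infty$ equals $R_\infty(\cc)$.
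\end{proof}

\section{Proof of Theorem \ref{thmm}}\label{secm}

We now produce minimizers that satisfy (a) and (b). When $\mathcal G=\Z$ we orient $\La$.

\subsection{A Plateau problem}
Let $\TT^k=(\R/2\pi\Z)^k$, and let $W=\{|z|\le2\}\times\TT^k$ with the flat metric. For small $t\ge0$ define a closed submanifold of $\pd W$ by
\[
\Gamma_t=\Big\{\Big(2\,\frac{p+t\varphi(p,y)}{|p+t\varphi(p,y)|},\,y\Big):p\in\La,\ y\in\TT^k\Big\},\qquad
\varphi=\sum_{i=1}^e\sin(y_i)\,\psi_i(p).
\]
A \emph{solution} is a current of least mass among those supported in $W$ with boundary $\Gamma_t$.

Fix $c_5>0$ such that $f\le\frac14(c_5t)^2$ on $\Gamma_t$ for all small $t$. For $1\le i\le e$, the equation
\[
F''+\frac{m-1}{r}F'-\frac{\mu_i}{r^2}F=F
\]
has a solution $F_i$ equal to $r^{\ga_i}$ times a power series in $r^2$ with positive coefficients. Normalize it by $F_i(2)=2$. There is $c_6>0$ with $r^{-\ga_i}F_i(r)\ge c_6$ for all $i$ and $r$. We now fix
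\begin{equation}\label{tau}
\tau=\min\{\tau_0,\ c_6/(4c_5)\}.
\end{equation}

\begin{lem}\label{lplat}
For all sufficiently small $t>0$ the following holds, with $\de=c_5t$. Let $V_j$ be integral varifolds in the interior of $W$, stationary for metrics that converge in $C^3$ to the flat metric. If $V_j$ converges there to a solution with boundary $\Gamma_t$, then $V_j$ satisfies (a) and (b) of Proposition \ref{pshoot} for large $j$.
\end{lem}
\begin{proof}
Let $P_t$ be any solution. The nearest point retraction of $\R^n\times\TT^k$ onto $W$ is $1$-Lipschitz, so $P_t$ minimizes in $\R^n\times\TT^k$. In particular it is stationary away from $\Gamma_t$. Apply Fact \ref{fmax} to $f+\eta|z|^2$ outside small neighborhoods of $\Gamma_t$, and let $\eta\to0$. This gives
\begin{equation}\label{fplat}
f\le\de^2/4\quad\text{on }\supp P_t .
\end{equation}

Let $P_0=(C\times\TT^k)\cap W$. Coning off $\Gamma_t$ in the $z$ variable shows that $\ms(P_t)\le\ms(P_0)+o(1)$ as $t\to0$. Any limit of the $P_t$ is supported in $P_0$ and has boundary $\Gamma_0$, so it equals $P_0$. Thus the masses converge, and $P_t\to P_0$ as varifolds. By Fact \ref{fall}, away from $\{z=0\}$ and up to the boundary, $P_t$ is the graph of a normal field $u^t$ that tends to zero in $C^2$.

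By \eqref{fplat} and Schauder estimates, $u^t/t$ converges along subsequences to a Jacobi field $u$, with $r|u|$ bounded and $u=2\varphi$ at $r=2$. We claim that
\[
u=\sum_{i=1}^e\sin(y_i)F_i(r)\psi_i .
\]
The right-hand side is a Jacobi field with the same boundary values. For each coefficient of the difference, the absolute value is subharmonic on $\{0<r<2\}\times\TT^k$, vanishes at $r=2$, and is $O(1/r)$. It is therefore at most $\eta r^{2-m}$ for every $\eta>0$. This proves the claim.

For the translate centered at $(0,y)$ with $|y'|=1$ we conclude that, as $t\to0$,
\[
\frac{\beta(u^y)\cdot y'}{\de}\longrightarrow\frac1{c_5}\sum_{i=1}^e\rho^{-\ga_i}F_i(\rho)\,y_i\sin y_i\ge\frac{c_6}{2c_5}\ge2\tau .
\]
The convergence is uniform in $y$ and in the choice of solution. So for small $t$ every solution satisfies (b). It also satisfies condition (3) of Definition \ref{dclose} for all $y\in\mathcal D$, with strict inequality on the closed cylinders.

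Fix such a $t$. These strict inequalities, and the bound $f<\de^2$ from \eqref{fplat}, pass to $V_j$ for large $j$ by Fact \ref{fall} and the compactness of $\mathcal D$. Condition (1) holds for large $j$ because the metrics converge.
\end{proof}

Fix $t$ as in Lemma \ref{lplat} with $c_5t\le\de_*$, and let $\mathsf m$ be the mass of a solution.

\subsection{Preparing a representative of $[\Si]$}
As in \cite{L1,L2}, we add a null-homologous singular cycle to a smooth representative. Since $c\ge2$, joining components by tubes lets us represent $[\Si]$ by a connected embedded submanifold $N$.

The set $\widehat C=C\cup\{\infty\}$ is a cycle in $S^n=\R^n\cup\{\infty\}$. Remove from $S^n$ one point that lies outside $\widehat C\cup\{|z|\le3\}$, and call the result $E$. Then $E\times\TT^k\cong\R^n\times\TT^k$ embeds in $\R^{n+k}$. We may therefore regard it as an open subset of a ball in $M\setminus N$. In particular $W\subset M$, and all $d$-cycles in $E\times\TT^k$ are null-homologous in $M$.

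Join $\widehat C\times\TT^k$ to $N$ by a thin tube that is attached at regular points and avoids $W$, respecting orientations if $\mathcal G=\Z$. Then apply an isotopy of $M$ that preserves $W$ and carries $\Gamma_0$ to $\Gamma_t$. We obtain a cycle
\[
T_0=T_{\rm in}+T_{\rm out}\in[\Si].
\]
Here $T_{\rm in}$ is supported in $W$ and has boundary $\Gamma_t$. The part $T_{\rm out}$ lies in $M\setminus W$, and apart from a $k$-dimensional torus it is a connected smooth submanifold with multiplicity one.

\subsection{Wrapping up the proof of Theorem \ref{thmm}}
Choose a metric $g_0$ on $M$ that equals the flat metric on $W$ and satisfies $\ms_{g_0}(T_{\rm out})>\mathsf m$. Choose a smooth function $\chi\ge0$ whose zero set is $W\cup\supp T_{\rm out}$. Let $\Omega_j$ be the non-empty open set of smooth metrics $g$ with
\[
\|g-(1+j\chi)g_0\|_{C^3(M,g_0)}<1/j .
\]
We claim that for some $j$, every minimizer in $[\Si]$ for every metric in $\Omega_j$ satisfies (a) and (b) in $W$. Proposition \ref{pshoot} then shows that the projection of $\sing_CT$ to the $y''$ variable contains a ball of dimension $k-e=d-d_0$, and the theorem follows.

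Suppose instead that $T_j$ is a minimizer for $g_j\in\Omega_j$ and violates (a) or (b), for each $j$. If $P$ is a solution, then $P+T_{\rm out}\in[\Si]$, and this cycle is supported where $\chi=0$. Hence
\[
\ms_{g_j}(T_j)\le\mathsf m+\ms_{g_0}(T_{\rm out})+o(1).
\]
Since $g_j\ge(1-o(1))(1+j\chi)g_0$, a subsequence of $T_j$ converges to a cycle $T\in[\Si]$ that is supported in $\{\chi=0\}$ and satisfies
\begin{equation}\label{mass}
\ms_{g_0}(T)\le\mathsf m+\ms_{g_0}(T_{\rm out})<2\,\ms_{g_0}(T_{\rm out}).
\end{equation}

By the constancy theorem, $T=\lambda T_{\rm out}$ in $M\setminus W$ for some $\lambda\in\mathcal G$. The cycle $T-\lambda T_0$ is supported in $W$, so $[\Si]=\lambda[\Si]$. Thus $\lambda\ne0$, and \eqref{mass} gives $\lambda=\pm1$. The restriction of $\lambda T$ to $W$ has boundary $\Gamma_t$, and by \eqref{mass} its mass is at most $\mathsf m$. So it is a solution.

On $W$ the metrics $g_j$ converge in $C^3$ to the flat metric. By Fact \ref{fall}, $T_j\to T$ as varifolds in the interior of $W$. Lemma \ref{lplat} now says that $T_j$ satisfies (a) and (b) for large $j$, which is a contradiction.\qed

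\section{Proof of Theorems \ref{thmc}, \ref{thmr} and \ref{thmu}}\label{sece}

Regard a normal field $\psi$ as a vector-valued function on $\La$. Its full derivative satisfies $|d\psi|^2=|\nabla^\perp\psi|^2+|A^\psi|^2$, so
\begin{equation}\label{qfull}
Q(\psi)=\int_\La|d\psi|^2-2|A^\psi|^2 .
\end{equation}
Recall also that translation fields lie in the kernel of $\mathcal L$ for every minimal cone.

\subsection{Proof of Theorem \ref{thmc}}
Let $q=\dim_\C X\ge8000$, and let $\widehat X\subset\C^{N+1}$ be the affine cone over $X$. Our cone is
\[
C=\{x^\ell:x\in\widehat X\}\subset\operatorname{Sym}^\ell\C^{N+1}.
\]
Products denote symmetrized tensor products, and the norm is that of the tensor power. The cone is complex, hence minimal. For $\ell\ge2$ it is a regular cone of dimension $m=2q+2$, with orientable link.

\subsubsection{The bound on $\alpha$}
Let $x\in\widehat X$ be a unit vector. Let $e_1,\dots,e_q$ be a unitary basis of $T_x\widehat X\cap x^\perp$, and let $\mathbf n$ be the complex second fundamental form of $\widehat X$ at $x$. The vectors $x^\ell$ and $\sqrt\ell\,x^{\ell-1}e_i$ form a unitary basis of the tangent space of $C$ at $p=x^\ell$.

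Expand the $\ell$-th power of $x+\sum w_ie_i+\frac12\mathbf n(w,w)$ to second order in $w$. We find that, in this basis, the complex second fundamental form of $C$ sends a symmetric tensor $\omega=\sum\omega_{ij}e_i\otimes e_j$ to
\[
(\ell-1)x^{\ell-2}\omega+x^{\ell-1}\mathbf n(\omega).
\]
The squared norm of this vector is $\frac{2(\ell-1)}\ell|\omega|^2+\frac1\ell|\mathbf n(\omega)|^2$, which is at most $3|\omega|^2$ for large $\ell$. So the component of the complex second fundamental form along any unit normal $\nu$ is a matrix of squared norm at most $3$. The real shape operator has twice this squared norm, and hence $\alpha^2\le6$.

\subsubsection{The bound on $\kappa$}
Let $p'=(x')^\ell$, with $x'\in\widehat X$ another unit vector. Write $x'=\lambda x+x^T+x^N$, where $x^T$ is in the span of the $e_i$ and $x^N$ is normal to $\widehat X$ at $x$. Put $s=1-|\lambda|^2$. Since $X$ is smooth and compact, $|x^N|^2\le c_Xs^2$ for a constant $c_X$. For $\ell\ge2c_X$ we get
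\begin{align*}
|(p')^{N_p}|^2&=1-(1-s)^\ell-\ell(1-s)^{\ell-1}\big(s-|x^N|^2\big)\\
&\le\binom\ell2s^2+c_X\ell s^2\le(\ell s)^2 .
\end{align*}
Thus $|(p')^{N_p}|\le\min\{1,\ell s\}$. On the other hand,
\[
|p-p'|^2\ge1-|\langle p,p'\rangle_\C|^2=1-(1-s)^\ell\ge\tfrac12\min\{1,\ell s\}.
\]
So $\kappa\le4$. Therefore $K\le4$, and (A1) holds because $m>16000$.

\subsubsection{Verifying (A2)}
The space $N_p$ is a complex subspace, and it does not change when $p$ is replaced by $e^{i\phi}p$. The quadratic form $\nu\mapsto|A^\nu|^2$ on it is Hermitian, and it does not change either. So $Q$ is diagonal with respect to the Fourier decomposition into fields of weight $j\in\Z$, meaning that $\psi(e^{i\phi}p)=e^{ij\phi}\psi(p)$.

Let $\mathcal O(1)$ be the hyperplane bundle of the Veronese embedding, restricted to $X$. A complex function $\eta$ of weight $j$ is a section of $\mathcal O(j)$. The Bochner--Kodaira identity gives
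\[
\int_\La|d\eta|^2=\int_\La(j^2+2qj)|\eta|^2+2|\nabla^{0,1}\eta|^2=\int_\La(j^2-2qj)|\eta|^2+2|\nabla^{1,0}\eta|^2 .
\]
For $j\ne0$, apply this to the components of $\psi$. By \eqref{qfull},
\[
Q(\psi)\ge(1+2q-12)\int_\La|\psi|^2 ,
\]
so $Q$ is positive definite on these weights.

A field of weight $0$ is a section of the holomorphic quotient bundle
\[
\mathcal N=(X\times\operatorname{Sym}^\ell\C^{N+1})/\widehat T,
\]
where $\widehat T$ is the bundle of tangent spaces of $C$. The normal connection is its Chern connection. By the Bochner--Kodaira identity, $\mathcal L-2\bar\pd^*\bar\pd$ is an operator of order zero on $\mathcal N$. It annihilates the translation fields, which are holomorphic and span every fiber. So it vanishes, and
\[
Q(\psi)=2\int_\La|\bar\pd\psi|^2 .
\]
It remains to see that every holomorphic section of $\mathcal N$ is a translation field. This holds if $H^1(X,\widehat T)=0$. There is an exact sequence
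\[
0\to\mathcal O(-1)\to\widehat T\to TX\otimes\mathcal O(-1)\to0,
\]
and $\mathcal O(1)$ is the $\ell$-th power of a fixed ample bundle. Since $q\ge2$, Serre duality and Serre vanishing show that $H^1$ of both outer terms is zero for large $\ell$ \cite[Corollary III.7.8]{Ha}. This proves (A2), and Theorem \ref{thmm} applies.\qed

\subsection{Proof of Theorem \ref{thmr}}
We use Takahashi's criterion \cite{Ta}: an isometric immersion of a $j$-manifold into a unit sphere is minimal if and only if its coordinates are Laplace eigenfunctions with eigenvalue $j$. We write $\lambda_1$ for the first non-zero Laplace eigenvalue.

\subsubsection{Making the first eigenvalue large}
Embed $\CP^a$, $a\ge2$, in the unit sphere of traceless Hermitian matrices, by sending a line to the normalized traceless part of its orthogonal projection. This is the standard minimal embedding by first eigenfunctions, and its image is disjoint from its antipodal image. With $l=\dim Y$, set
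\[
Y'=\sqrt{\tfrac{l}{l+2a}}\;Y\times\sqrt{\tfrac{2a}{l+2a}}\;\CP^a .
\]
This is a minimal submanifold of a unit sphere, $Y'\cap(-Y')=\emptyset$, and
\[
\lambda_1(Y')=(l+2a)\min\{\lambda_1(Y)/l,\,1\}.
\]
Fix $a$ so large that $\lambda_1(Y')\ge6$. Let $\alpha_0,\kappa_0$ be the constants $\alpha,\kappa$ of $Y'$. Our link is
\[
\La=\{x\otimes\omega:x\in Y',\ \omega\in S^b\}.
\]
It is embedded because $Y'\cap(-Y')=\emptyset$. It is isometric to $Y'\times S^b$, and it is minimal by Takahashi's criterion.

\subsubsection{Verifying (A1)}
Regard a normal vector $\nu$ at $p=x\otimes\omega$ as a matrix. Then $\nu\omega$ is normal to the cone over $Y'$ at $x$. For orthonormal bases $e_i$ of $T_xY'$ and $f_j$ of $T_\omega S^b$ we have
\begin{equation}\label{ten}
|A^\nu|^2=|A_{Y'}^{\nu\omega}|^2+2\sum_{i,j}\langle e_i,\nu f_j\rangle^2\le\alpha_0^2|\nu\omega|^2+2|\nu|^2 .
\end{equation}
So $\La$ is not totally geodesic, and $\alpha^2\le\alpha_0^2+2$.

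For $p'=x'\otimes\omega'$ write
\[
p'=x\otimes\omega'+(x'-x)\otimes\omega+(x'-x)\otimes(\omega'-\omega).
\]
The first term is tangent to the cone at $p$. Put $s_1=\frac12|x-x'|^2$ and $s_2=\frac12|\omega-\omega'|^2$. Then
\[
|(p')^{N_p}|\le(\kappa_0+1)(s_1+s_2),\qquad\tfrac12|p-p'|^2=s_1+s_2-s_1s_2 .
\]
We have $s_2\le2$, and $s_1\le2-\eta$ for some $\eta>0$ depending only on $Y'$. Hence $s_1s_2\le\frac{4-2\eta}{4-\eta}(s_1+s_2)$. It follows that $\kappa$, and so $K$, is bounded independently of $b$. Thus (A1) holds for large $b$.

\subsubsection{Verifying (A2)}
It suffices to show that $Q(\psi)>0$ for each non-zero $\psi$ that is $L^2$-orthogonal to the translation fields. Such a $\psi$ has mean zero as a vector-valued function. So for $b\ge6$,
\[
\int|d\psi|^2\ge6\int|\psi|^2 .
\]
Let $\bar\psi(x)$ be the average of $\psi$ over $S^b$. Averaging over $\omega$ and using the Poincar\'e inequality on $S^b$, we get
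\begin{align*}
\int|\psi\omega|^2&\le2\int|\bar\psi\omega|^2+2\int|\psi-\bar\psi|^2\\
&\le\frac2{b+1}\int|\psi|^2+\frac2b\int|d\psi|^2\le\frac3b\int|d\psi|^2 .
\end{align*}
By \eqref{qfull} and \eqref{ten},
\[
Q(\psi)\ge\Big(1-\frac46-\frac{6\alpha_0^2}b\Big)\int|d\psi|^2>0
\]
for large $b$. Theorem \ref{thmm} applies.\qed

\subsection{Proof of Theorem \ref{thmu}}
For $s>1$ let
\[
X_s=\C/(\Z+is\Z)\times\CP^{8000}.
\]
These varieties are pairwise non-isomorphic, and each is isomorphic to its complex conjugate. Let $C_s$ be an eventually stable cone over $X_s$ given by Theorem \ref{thmc}, with $\ell\ge2$.

The cones $C_s$ are pairwise non-congruent. Indeed, a real $2$-dimensional subspace contained in $C_s$ must be a complex line. Otherwise $C_s$ would contain its complex span, whereas a Veronese image with $\ell\ge2$ contains no projective line. So a linear isometry $R$ taking $C_s$ to $C_{s'}$ satisfies $R(ip)=\pm iR(p)$ for $p\in C_s$. The sign is constant because the link is connected. Thus $R$ is complex linear or antilinear on the span of $C_s$, and $s=s'$. The cylinders $C_s\times\R^k$ are then non-congruent as well, since the factor $\R^k$ is the singular set.

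For uncountably many $s$, the codimension $c$ and the number $d_0$ of Definition \ref{defst} are the same. Take $d=d_0$, and let $[\Si]$ be the class of a coordinate subtorus of $\TT^{d+c}$. Each of these $s$ gives a non-empty open set $\Omega_s$ of metrics. The space of smooth metrics has a countable base. So some non-empty basic open set is contained in $\Omega_s$ for uncountably many $s$, and this open set has the required property.\qed

\section{Discussions}\label{secd}

\subsection{The role of the Euclidean factor}
The link of a non-flat regular complex cone is invariant under $p\mapsto-p$. By Ohnita \cite{Oh}, the only stable closed minimal submanifolds of a real projective space are totally geodesic. So the link has an unstable variation that is odd under $p\mapsto-p$. Translation fields are even, and therefore the index of the link exceeds the dimension of the ambient Euclidean space. By \cite{CLW1}, such a cone cannot occur in a generic metric on a minimal submanifold all of whose singular points have multiplicity one tangent cones with smooth links. Thus the cones of Theorem \ref{thmc} are unstable as isolated singularities, and they become stable only after multiplication by a Euclidean factor. This resembles the Thom--Boardman strata of smooth maps, with $e$ in the role of the codimension of a singularity type.

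\subsection{What is not proved here}
Our dimensions and codimensions are large. We do not settle the cases of generic smoothness that Liu conjectures in \cite{L1}, namely $c=1$, $c=2$, $d=3<c$ and $d=4<c$ in integral homology. The mechanism cannot apply to hypersurfaces, because the unit normal of a non-flat link has $Q<0$.

Hypothesis (A1) is used only through Lemma \ref{lbar} and the inequality $m\ge5$, and we expect that it can be weakened considerably. We expect the sign condition in (A2) to be essential.

\begin{ques}
If $Q(\psi)<0$ for some normal field $\psi$ on the link of a regular cone $C$, is $C\times\R^k$ absent from generic minimizers for every $k$?
\end{ques}

\end{document}
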